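# Optimal boundary regularity of instanton gluing maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feehan and Leness obtain gluing charts for anti-self-dual connections with one bubble that are $C^1$ up to scale $\lambda=0$. We construct charts for any number of bubbles at distinct points, allowing obstructions and stabilizers. They are real analytic up to the corners if the metric is conformally flat near the bubble points. For every smooth metric they are $C^{3,\alpha}$ for all $\alpha<1$. This is optimal: the Bach tensor obstructs $C^4$ regularity in every gauge.

## 1. Results

Throughout, $(X,g)$ is a closed connected oriented smooth Riemannian four-manifold, $G\subset U(n)$ is a compact Lie group, and an *instanton* is an anti-self-dual (ASD) connection.

### Previous work

Gluing charts go back to Taubes and Donaldson [T, DK]. The best general result I know on their regularity at $\lambda=0$ is the main gluing theorem of Feehan and Leness [FL], with its corollaries. It gives a $C^1$ gluing map and a $C^1$ obstruction map for one bubble, first for metrics conformally flat near the bubble point and then for all metrics.

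There are several related results.

- Groisser [G] proved that the $L^2$ metric on Donaldson's charge-one collar is $C^{1,\alpha}$ for small $\alpha$.
- Chen [C] constructed smooth orbifold atlases on compactified moduli spaces by patching gluing maps. Our question, the differentiability of the connections themselves at $\lambda=0$, is different.
- Yin, Waldron–Yin and Gauvrit [Y, WY, Ga] found the leading terms of the curvature on Yang–Mills necks.
- Complex-analytic gluing is available when the whole manifold has an integrable twistor space [DF]. We make no such global assumption.

### Notation

A *configuration* $\mathfrak c=(A_0;(\bar x_i,A_i)_{i=1}^N)$ consists of an instanton $A_0$ on $X$, distinct points $\bar x_i$, and non-flat instantons $A_i$ on $S^4=\mathbb R^4\cup\{\infty\}$. Fix oriented orthonormal frames near the $\bar x_i$, and put $f_{x,\lambda}(z)=\exp_x(\lambda z)$.

Let $\widehat{\mathcal M}$ be the set of configurations with $N\ge0$, modulo gauge equivalence and translations and dilations of each bubble. It has the bubble-tree topology. Thus instantons $A^k$ converge to $\mathfrak c$ if their energies converge to its total energy and, modulo gauge,
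$$A^k\to A_0\ \text{ in }C^\infty_{\rm loc}(X\setminus\{\bar x_i\}),\qquad f_{x_i^k,\lambda_i^k}^*A^k\to A_i\ \text{ in }C^\infty_{\rm loc}(\mathbb R^4)$$
for some $x^k_i\to\bar x_i$ and $\lambda_i^k\to0$. Bubbles already present in a sequence converge on $S^4$, together with their attaching points. We do not treat bubbles attached to other bubbles.

Fix $\mathfrak c$. Let $\Gamma$ be the product of the stabilizers of $A_0,\dots,A_N$, and let $\mathcal H^j_{A}$ be the harmonic spaces of the deformation complex of $A$. Put
$$\mathcal H=\mathcal H^1_{A_0}\oplus\bigoplus_{i\geq1}\mathcal H^1_{A_i}/\mathbb R^5,$$
where $\mathbb R^5$ consists of the infinitesimal translations and dilations.

For small $\delta>0$ let $M_0=X\setminus\bigcup B_\delta(\bar x_i)$ and $M_i=\{|z|\le1/\delta\}$. For $x=(x_i)$ near $\bar x$, choose diffeomorphisms $\psi_x$ of $X$, smooth in $x$, with $\psi_{\bar x}=\mathrm{id}$. We require $\psi_x=f_{x_i,1}f_{\bar x_i,1}^{-1}$ near $\overline B_\delta(\bar x_i)$, and $\psi_x=\mathrm{id}$ outside the balls $B_{2\delta}(\bar x_i)$.

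The *pieces* of a connection $A$ with centres $x$ and scales $\lambda$ are $\psi_x^*A|_{M_0}$ and $f^*_{x_i,\lambda_i}A|_{M_i}$. When $\lambda_i=0$, the $i$-th piece is the restriction of the $i$-th bubble.

### The theorems

**Theorem A.** *For every $\mathfrak c$ and every sufficiently small $\delta$ there is a parameter space*
$$\mathcal P=U\times G^N\times D\times[0,\lambda_0)^N\ni(h,\rho,x,\lambda),$$
*where $U\subset\mathcal H$ is a ball about $0$ and $D\subset X^N$ is a neighbourhood of $\bar x$. There are $\Gamma$-equivariant maps*
$$\chi:\mathcal P\to\mathcal H^2_{A_0},\qquad \Xi:\mathcal P\to\prod_{j=0}^N\{H^4\text{ connections on }M_j\}$$
*and a gluing map $\gamma:\chi^{-1}(0)\to\widehat{\mathcal M}$ with the following properties.*

1. *The configuration $\gamma(\zeta)$ has pieces $\Xi(\zeta)$, and has a bubble at $x_i$ exactly when $\lambda_i=0$. Moreover $\gamma(0,\rho,\bar x,0)=\mathfrak c$. After dividing by $\Gamma$ and forgetting $\rho_i$ wherever $\lambda_i=0$, the map $\gamma$ is a homeomorphism onto an open neighbourhood of $\mathfrak c$.*

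2. *The maps $\chi$ and $\Xi$ are $C^{3,\alpha}$ on $\mathcal P$, including its corners, for every $\alpha<1$. The map $(\Xi,\rho,x,\lambda)$ is an embedding. On interior compact subsets of the $M_j$, this regularity holds in every $C^m$ norm.*

3. *Suppose $g$ is conformally flat near the $\bar x_i$, and use a conformal representative that is flat there. Then (2) holds with "real analytic" in place of $C^{3,\alpha}$. On the remaining annuli $\lambda_i/\delta<|z-x_i|<\delta$, the connection is, in polar coordinates and a suitable gauge, an analytic function of the parameters, $|z-x_i|$ and $\lambda_i/|z-x_i|$, including where the last two vanish.*

Part (3) has the flatness hypothesis of the main gluing theorem of [FL]. It does not require $g$ to be analytic elsewhere. In [FL], derivatives at $\lambda=0$ are defined through $\lambda$-dependent identifications of Sobolev spaces. We use ordinary derivatives on fixed domains and describe the necks separately. No result of [FL] is used.

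**Corollary.** *In case (3), $\mathfrak c$ has arbitrarily small neighbourhoods in which the instantons form finitely many connected components. If $\mathfrak c$ is a limit of instantons, it is the endpoint of an arc of instantons whose parameters are analytic up to the endpoint.*

Indeed, $\chi^{-1}(0)\cap\{\text{all }\lambda_i>0\}$ is semianalytic. Relatively compact semianalytic sets have finitely many components and satisfy the curve selection lemma [BM]. No genericity is needed.

For the next theorem, view $I\in\Lambda^+$ and $J\in\Lambda^-$ as skew matrices. The Bach tensor $B$ acts as a map $\Lambda^+\to\Lambda^-$ by $\langle B\cdot I,J\rangle=\langle B,IJ\rangle$, and this map vanishes only if $B=0$.

Let $F_{A_1}(\infty)\in\Lambda^+\otimes\mathfrak g$ be the curvature at $0$ of the pullback of $A_1$ by $z\mapsto z/|z|^2$. A *gluing angle* of a family converging to $\mathfrak c$ identifies the bubble's fibre at $\infty$ with the fibre at $\bar x_1$. It is a limit of radial parallel transports from radius $R\lambda$ to radius $1/R$, where first $\lambda\to0$ along a sequence and then $R\to\infty$.

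**Theorem B.** *There are compact sets $K_0\subset X\setminus\{\bar x_i\}$ and $K_1\subset\mathbb R^4$ with the following property. Let instantons $A^\lambda$ converge to $\mathfrak c$ as $\lambda\downarrow0$, the first bubble having centre $x(\lambda)$ and scale $\lambda$. Suppose that $x(\lambda)$ and, in some gauges, $A^\lambda|_{K_0}$ and $f^*_{x(\lambda),\lambda}A^\lambda|_{K_1}$ are $C^4$ in $\lambda$ up to $\lambda=0$, in every $C^m$ norm. Then every gluing angle $\rho$ of the family satisfies*
$$\big\langle F_{A_0}(\bar x_1),\ B(\bar x_1)\cdot\mathrm{Ad}_\rho F_{A_1}(\infty)\big\rangle=0.\tag{1}$$

For example, let $G=SU(2)$ and $X=S^4$, with a metric close to the round one and $B(\bar x_1)\neq0$. Let $A_1$ be the basic instanton, and let $A_0$ be a $g$-instanton close to it. Then $\mathcal H^0_{A_0}=\mathcal H^2_{A_0}=0$, so every angle occurs by Theorem A. Both curvatures in (1) are invertible $3\times3$ matrices, and $SO(3)$ spans all $3\times3$ matrices. Hence (1) fails for an open dense set of $\rho$. **So Theorem A(2) cannot be improved to $C^4$, even for one unobstructed bubble.**

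The key to analyticity is Theorem C below, which linearizes the ASD equation on a flat neck exactly.

## 2. Linearizing the flat neck

Let $\mathcal E^s$ be the space of coclosed $\mathfrak g$-valued one-forms of Sobolev class $H^s$ on the unit sphere $S^3$. On it, $L=-*d$ is self-adjoint with spectrum $\{\pm2,\pm3,\dots\}$ [F]. Write $P_k$ for the eigenprojections and $\Pi_\pm$ for the positive and negative projections. The map $\omega\mapsto\iota_z\omega$ identifies $\Lambda^\mp\otimes\mathfrak g$ with the eigenspace for $\pm2$.

A connection $b(t)+c(t)\,dt$ on $\mathbb R\times S^3$ is ASD when $\dot b-d_bc=-*F_b$. For small $b\in\mathcal E^s$, let $c_0(b)$ be the solution with mean zero of $d^*d_bc_0=d^**(b\wedge b)$. Put
$$V(b)=Lb+d_bc_0(b)-*(b\wedge b).$$
For $s\ge2$, $V-L$ is an analytic map $\mathcal E^s\to\mathcal E^s$ vanishing to second order at $0$. For coclosed $b(t)$, the ASD equation says
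$$c=c_0(b)+\bar c,\qquad \dot b=V(b)+[b,\bar c],$$
where $\bar c(t)\in\mathfrak g$ is the mean of $c$.

**Theorem C.** *For $s\ge3$ there are real analytic germs $\Theta:(\mathcal E^s,0)\to(\mathcal E^s,0)$ and $\kappa:(\mathcal E^s,0)\to(\mathfrak g,0)$, independent of $s$ and equivariant under $G\times SO(4)$, such that $D\Theta(0)=1$ and*
$$D\Theta(b)\big(V(b)+[b,\kappa(b)]\big)=L\,\Theta(b)$$
*for all $b\in\mathcal E^{s+1}$ that are small in $\mathcal E^s$.*

We show that the flow is periodic in imaginary time, up to a constant gauge transformation. This uses a Lorentzian form of Ward's twistor correspondence [W], and is related to the trivial scattering of self-dual fields familiar in physics. We then apply the Cartan–Bochner averaging argument.

**Lemma 1.** *Let $b,b'$ be coclosed matrix-valued one-forms on $S^3$ with small sup norms. If a Lipschitz matrix function $H$ satisfies $dH=Hb-b'H$, then $H$ is constant.*

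*Proof.* Let $\bar H$ be the mean of $H$. The form $\bar Hb-b'\bar H$ is coclosed, hence orthogonal to $dH$. So
$$\|dH\|_2\le(\|b\|_\infty+\|b'\|_\infty)\|H-\bar H\|_2.$$
The Poincaré inequality gives $dH=0$. ∎

*Proof of Theorem C.* **Imaginary time.** The group $e^{i\theta L}$ is unitary on $\mathcal E^s_{\mathbb C}$. By Duhamel's formula and contraction, the equation $\partial_\theta b=iV(b)$ has a solution $\Phi_\theta(b)$ for $|\theta|\le6\pi$ and small initial data $b$. It is holomorphic in $b$, and $D\Phi_\theta(0)=e^{i\theta L}$.

Write $b(\theta)=\Phi_\theta b$. The complex connection $\mathbf A=b(\theta)+ic_0(b(\theta))\,d\theta$ is $C^1$, and its curvature is
$$\mathbf F=-i\,d\theta\wedge *F_{b(\theta)}+F_{b(\theta)}.$$
For every oriented orthonormal frame $(v,w,w')$ of $S^3$, this gives
$$\mathbf F(\partial_\theta+v,\ w-iw')=0.\tag{2}$$

**Periodicity.** Fix $(\theta,z)$ with $|\theta|\le4\pi$. For a unit vector $v\perp z$, consider the null geodesic
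$$\tau\mapsto(\theta+\tau,\ z\cos\tau+v\sin\tau),\qquad0\le\tau\le2\pi.$$
Its endpoints $(\theta,z)$ and $(\theta+2\pi,z)$ do not depend on $v$. Let $H(\theta,z,v)$ be parallel transport along it.

Varying $v$ in a direction $w\perp z,v$ gives the variation field $w\sin\tau$. The resulting derivative of $H$ is the integral of the curvature evaluated on the velocity and this field, composed with parallel transports. By (2), $H$ satisfies the Cauchy–Riemann equation in $v\in S^2$. It is therefore independent of $v$.

Put $\mathbf A'(\theta)=\mathbf A(\theta+2\pi)$. Since $H$ can be computed along any null geodesic, it intertwines the parallel transports of $\mathbf A$ and $\mathbf A'$ along each of them. Null vectors span the tangent space, so
$$dH=H\mathbf A-\mathbf A'H.$$
By Lemma 1, $H$ is independent of $z$. Averaging the $d\theta$ component over $S^3$ gives $\partial_\theta H=0$, because $c_0$ has mean zero. Thus $H=H(b)$ is a constant matrix, and
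$$\Phi_{\theta+2\pi}b=H(\Phi_\theta b)H^{-1}.$$

Since $H$ is the holonomy of a small $\mathfrak g_{\mathbb C}$-valued form, $H=\exp(2\pi i\kappa(b))$ with $\kappa(b)\in\mathfrak g_{\mathbb C}$ small. The map $\kappa$ is holomorphic and is invariant under $\Phi_\theta$ and $SO(4)$. It is equivariant under $G$ and under small elements of $\exp\mathfrak g_{\mathbb C}$.

Let $\sigma$ be conjugation with respect to $\mathfrak g$. Then $\sigma\Phi_\theta=\Phi_{-\theta}\sigma$, and the connection for $\sigma b$ is the conjugate of the time reflection of $\mathbf A$. Hence $H(\sigma b)=\sigma(H(b))^{-1}$, which gives $\kappa\sigma=\sigma\kappa$.

**Averaging.** It follows that
$$\Psi_\theta b=e^{-i\theta\kappa(b)}(\Phi_\theta b)e^{i\theta\kappa(b)}$$
is a $2\pi$-periodic flow, generated by $i(V(b)+[b,\kappa(b)])$. It satisfies $\sigma\Psi_\theta=\Psi_{-\theta}\sigma$ and $D\Psi_\theta(0)=e^{i\theta L}$. Define
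$$\Theta(b)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-i\theta L}\Psi_\theta b\,d\theta.$$
This map is holomorphic and equivariant, commutes with $\sigma$, and has $D\Theta(0)=1$. Since $e^{2\pi iL}=1$, we have $\Theta\Psi_\theta=e^{i\theta L}\Theta$. Differentiating at $\theta=0$ proves the theorem. ∎

## 3. Necks for an arbitrary metric

### The equation

Use the coordinates $f_{x,\delta}$ and write $r=|z|=e^t$. The metric is conformal to $dt^2+g_r$. On two-forms, the Hodge star of $g_r$ is $(1+r^2K(r,x))*$. Here $K$ is smooth up to $r=0$ and is $O(\delta^2)$ with all derivatives. It vanishes if $g$ is flat on the ball.

Say that $b+c\,dt$ is in *neck gauge* if $b(t)$ is small and coclosed and $\bar c=\kappa(b)$. We use two consequences of standard results of Uhlenbeck (see [DK, Chapters 2 and 4]).

**(G1)** *A connection of class $C^{10}$ on a cylinder, with curvature small in $C^5$, has a neck gauge with $b(t)$ uniformly small in $H^4$. A neck gauge is unique up to one constant element of $G$.*

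Indeed, each slice has a small Coulomb gauge. It is unique up to a constant by Lemma 1, and the implicit function theorem makes it regular in $t$. The remaining freedom $k(t)\in G$ is fixed by solving $\dot k=(\kappa(b)-\bar c)k$. By $\varepsilon$-regularity, (G1) applies to instantons with small energy on a slightly longer cylinder.

**(G2)** *A connection with bounded coefficients and $F^+=0$ in distributions is gauge equivalent to a smooth instanton. Local $L^8$ convergence of such connections implies smooth convergence modulo gauge.*

Indeed, on small rescaled balls the implicit function theorem gives a Coulomb gauge in $L^8$, and elliptic regularity applies.

In neck gauge, the ASD equation gives $c=c_0(b)+\kappa(b)+r^2\phi$, where $\phi$ has mean zero and $d^*d_b\phi=d^*(K*F_b)$. By Theorem C, it is then equivalent to the following equation for $q=\Theta(b)$:
$$\dot q=Lq+r^2R(r,q),\qquad R=D\Theta(b)(d_b\phi-K*F_b).\tag{3}$$
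We suppress the smooth parameter $x$.

We can write $R(r,q)=m(r,q)q$. Here $m$ is smooth for small $q\in\mathcal E^3$, takes values in the bounded operators $\mathcal E^4\to\mathcal E^3$, and is $O(\delta^2)$ with all derivatives. To see this, express $db$ through $b$ and its Lie derivatives along Killing fields $Y$. Then use
$$b=\int_0^1D\Theta^{-1}(\tau q)\,q\,d\tau,\qquad \mathcal L_Yb=D\Theta^{-1}(q)\mathcal L_Yq.$$
The second identity follows from $SO(4)$-equivariance.

### Linear estimates

On a unit $t$-interval put
$$\mathcal X=L^2\mathcal E^4\cap H^1\mathcal E^3\subset C^0\mathcal E^{7/2},\qquad\mathcal Y=L^2\mathcal E^3.$$
On longer intervals use the supremum of these norms over unit subintervals. Then $R$ is a smooth map from a ball in $\mathcal X$ to $\mathcal Y$. All its derivatives are $O(\delta^2)$, uniformly in the length.

For functions on the neck, $O(\omega(r))$ means that the norm on each unit interval is at most $C\omega$ there. We use $\mathcal X$ for solutions and $\mathcal Y$ for right-hand sides. Duhamel's formula in each eigenspace of $L$ gives the following standard facts.

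**(L1)** On $\mu\le r\le1$, with $\mu\le1/e$, the map
$$w\mapsto(\dot w-Lw,\ \Pi_+w|_{r=1}+\Pi_-w|_{r=\mu})$$
is an isomorphism $\mathcal X\to\mathcal Y\oplus\mathcal E^{7/2}$, with inverse bounded independently of $\mu$. The same holds on half-infinite intervals with weight $r^\beta$, $|\beta|<2$, omitting the condition at the infinite end.

**(L2)** On $0<r\le1$, suppose $w=O(r^{-1})$ and $\dot w-Lw=O(r^\beta)$, where $\beta>-1$ is not an eigenvalue. Then $w=\sum_{2\le k<\beta}r^ke_k+O(r^\beta)$ with $Le_k=ke_k$. The coefficients and remainder are bounded linear functions of the data.

### The neck map

For $p\in\mathcal E^{7/2}$ write $p_\pm=\Pi_\pm p$. Let $p$ and $\delta$ be small. By (L1) and contraction, (3) has a unique solution $q$ on $\mu\le r\le1$, in a fixed small ball of $\mathcal X$, such that
$$\Pi_+q|_{r=1}=p_+,\qquad\Pi_-q|_{r=\mu}=p_-.$$
Likewise it has a unique small solution $u$ on $0<r\le1$ with $\Pi_+u|_{r=1}=p_+$. Define
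$$S(\mu,x,p)=\Pi_-q|_{r=1}+\Pi_+q|_{r=\mu},\qquad S(0,x,p)=\Pi_-u|_{r=1}.$$

**Proposition 2.** *The map $S$ extends across $\mu=0$ as a map of class $C^{3,\alpha}$ for every $\alpha<1$. If $K=0$, it extends analytically.*

*Proof.* Put $y=\mu/r$. If $K=0$, then
$$q=r^{|L|}p_++y^{|L|}p_-,\qquad S=\mu^{|L|}p=\sum_{k\ge2}\mu^k(P_k+P_{-k})p.\tag{4}$$
The series converges in operator norm for $|\mu|<1$.

In general, fix $0<\epsilon<1$. We construct $q$ up to an error $O(\mu^{4-\epsilon})$. Each term below is smooth in $(x,p)$, with bounded derivatives in the indicated weighted space.

**Leading terms.** Applying (L2) twice to (3) gives
$$u=r^2u_2+r^3u_3+O(r^{4-\epsilon}),\qquad Lu_k=ku_k.\tag{5}$$
For $k=2,3$ put $p_k=P_{-k}p$. Let $v=y^{|L|}p_-$ and $\bar v=y^2p_2+y^3p_3$, so that $v-\bar v=O(y^4)$. Write
$$DR(r,0)=R_2+rR_3+r^2R_4+\cdots,$$
where $D$ differentiates in $q$.

The function $Z(r,y)=R(r,v)-DR(r,0)\bar v$ and its $r$-derivatives are $O(y^4)$. Taylor's formula gives
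$$R(r,u+v)-R(r,u)=DR(r,u)\bar v+Z(r,y)+O(r^2y^4).$$
Multiply by $r^2$, expand $Z$ in $r$, and use $ry=\mu$:
$$\begin{aligned}r^2\big(R(r,u+v)-R(r,u)\big)={}&\mu^2\big(DR(r,u)p_2+y^{-2}Z(0,y)\big)\\&+\mu^3\big(r^{-1}DR(r,u)p_3+y^{-3}\partial_rZ(0,y)\big)+O(\mu^4).\end{aligned}\tag{6}$$

**Outer corrections.** The operator $\mathcal D=\partial_t-L-r^2DR(r,u)$ is a small perturbation of $\partial_t-L$. By (L1) there are $w_2=O(1)$ and $w_3=O(r^{-1})$ on $0<r\le1$ with
$$\mathcal Dw_2=DR(r,u)p_2,\qquad\mathcal Dw_3=r^{-1}DR(r,u)p_3,\qquad\Pi_+w_k|_{r=1}=0.$$
Since $0$ and $\pm1$ are not eigenvalues, (L2) gives
$$\begin{aligned}w_2&=-L^{-1}R_2p_2+r(1-L)^{-1}R_3p_2+O(r^{2-\epsilon}),\\w_3&=-r^{-1}(1+L)^{-1}R_2p_3-L^{-1}R_3p_3+O(r^{1-\epsilon}).\end{aligned}$$
So at $r=\mu$ we have $\mu^2w_2+\mu^3w_3=\mu^2\ell_2+\mu^3\ell_3+O(\mu^{4-\epsilon})$, with $\ell_2,\ell_3$ independent of $\mu$.

**Inner corrections.** On $0<y\le1$, where $\partial_t=-y\partial_y$, solve
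$$(\partial_t-L)W_2=y^{-2}Z(0,y),\qquad(\partial_t-L)W_3=y^{-3}\partial_rZ(0,y),$$
with $\Pi_-W_k|_{y=1}=-\Pi_-\ell_k$. By (L1), $W_2=O(y^{2-\epsilon})$ and $W_3=O(y)$.

**The error.** Let $w=\mu^2(w_2+W_2)+\mu^3(w_3+W_3)$. On the neck $w=O(\mu^2)$, and
$$r^2\big(R(r,u+v+w)-R(r,u+v)\big)=r^2DR(r,u)(\mu^2w_2+\mu^3w_3)+O(\mu^{4-\epsilon}).$$
Together with (6), this shows that $u+v+w$ solves (3) up to $O(\mu^{4-\epsilon})$. By (5) and the choice of boundary values, it satisfies both boundary conditions to the same order. The contraction estimate gives
$$q=u+v+w+O(\mu^{4-\epsilon}).\tag{7}$$
Taking boundary values,
$$S=S(0,x,p)+\mu^2S_2(x,p)+\mu^3S_3(x,p)+E,\qquad E=O(\mu^{4-\epsilon}),$$
where the coefficients are smooth with bounded derivatives.

**Derivatives of the error.** All derivatives of $S$ in $(\log\mu,x,p)$ are uniformly bounded. To see this, identify $t$-intervals of nearby lengths by diffeomorphisms that are the identity outside the first unit interval. The equation then depends smoothly on $\log\mu$, with uniform bounds, and the implicit function theorem applies with (L1).

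So $E$ has bounded derivatives of every order in these variables. On each line we apply the interpolation inequality
$$\|E\|_{C^k}\le C\|E\|_{C^0}^{1-k/m}\|E\|_{C^m}^{k/m},$$
with $m$ large and intervals of fixed length, and then polarize. As $\epsilon$ was arbitrary, on a slightly smaller domain we obtain
$$\partial_\mu^jD_{x,p}^kE=O(\mu^{4-j-\epsilon})\qquad\text{for all }j,k\text{ and }\epsilon>0.$$
Thus $E$, extended by zero to $\mu\le0$, is $C^{3,1-\epsilon}$. ∎

## 4. Proof of Theorem A

We match boundary values, in the spirit of [KM, Sections 18–19]. In case (3), choose parallel frames and take $\psi_x(z)=z+\beta(z)(x_i-\bar x_i)$ near $\bar x_i$, with $\beta$ a cutoff. Then $\psi_x^*g$ is analytic in $x$.

### Step 1. Preparations

**Stabilizers and obstructions.** For small $\delta$, the connections $A_j$ and $A_j|_{M_j}$ have the same stabilizer. Also, no nonzero $a\in\mathcal H^1_{A_j}$ is $d_{A_j}$-exact on $M_j$.

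Indeed, as $\delta\downarrow0$ the stabilizers form a decreasing family of compact Lie groups. The spaces of pairs $(a,\xi)$ with $a=d_{A_j}\xi$ on $M_j$ form a decreasing family of finite-dimensional spaces. Both families become constant, and sections with bounded covariant derivative extend across points.

By the Weitzenböck formula, $\mathcal H^2_{A_i}=0$ for $i\ge1$. Multiply $\mathcal H^2_{A_0}$ by a cutoff that vanishes on the balls $B_{2\delta}(\bar x_i)$ and equals $1$ outside the balls $B_{3\delta}(\bar x_i)$. For small $\delta$ this gives a $\Gamma$-invariant space $\mathcal O$ projecting isomorphically onto $\mathcal H^2_{A_0}$.

**Centres and scales.** The measure $e_i=\operatorname{tr}(F_{A_i}\wedge F_{A_i})$ is positive, finite, nonzero and absolutely continuous. No nontrivial map $z\mapsto\nu z+z_0$ with $\nu>0$ preserves it. Hence the infinitesimal action of this five-dimensional group on $e_i$ is injective. Choose $\varphi_i\in C_c^\infty(\mathbb R^4;\mathbb R^5)$ so that
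$$n_i(A)=\int\varphi_i\operatorname{tr}(F_A\wedge F_A)$$
has invertible derivative along the orbit of $A_i$. Take $\delta$ small enough that $\operatorname{supp}\varphi_i\subset M_i$. Call a centre and scale *normalized* if $n_i$ of the corresponding piece equals $n_i(A_i)$.

**Boundary values.** Trivialize the bundles by radial transport from $\bar x_i$ and from $\infty$. In these trivializations $\Gamma$ acts by constants. On unit cylindrical collars of the boundary spheres, the $A_j$ are $O(\delta^2)$ with all derivatives.

For a small one-form $b\in H^{7/2}(S^3)$, the implicit function theorem gives a unique small $\xi$ with mean zero such that $e^\xi\cdot b$ is coclosed. Put $Q(b)=\Theta(e^\xi\cdot b)$. This map is analytic and $G$-equivariant.

### Step 2. The equations

Let $a_j\in H^4(M_j)$ lie in the Coulomb–Neumann slice
$$d_{A_j}^*a_j=0,\qquad *a_j|_{\partial M_j}=0.$$
By the slice theorem, a small ball in this slice, modulo the stabilizer, parametrizes the gauge classes near $A_j|_{M_j}$. Any gauge equivalence between two points of the ball lies in the stabilizer.

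Let $Q_i^{\rm out}$ and $Q_i^{\rm in}$ be $Q$ of the boundary values of $A_0+a_0$ and $A_i+a_i$ at the $i$-th neck. With $o\in\mathcal O$ and $\mu_i=\lambda_i/\delta^2$, consider the system
$$\begin{gathered}F^+_{A_0+a_0}+o=0,\qquad F^+_{A_i+a_i}=0,\qquad n_i(A_i+a_i)=n_i(A_i),\\\Pi_-Q_i^{\rm out}+\Pi_+\mathrm{Ad}_{\rho_i}Q_i^{\rm in}=S\big(\mu_i,x_i,\ \Pi_+Q_i^{\rm out}+\Pi_-\mathrm{Ad}_{\rho_i}Q_i^{\rm in}\big).\end{gathered}\tag{8}$$
Self-dual parts are taken for the metrics $\psi_x^*g$ and $\lambda_i^{-2}f^*_{x_i,\lambda_i}g$, and then projected to the fixed bundles $\Lambda^+$. The second metric is smooth across $\lambda_i=0$, where it is Euclidean.

By Proposition 2, the system is $C^{3,\alpha}$ in all variables across $\lambda=0$, and analytic in case (3). It is $\Gamma$-equivariant, where $(k_j)\in\Gamma$ sends $\rho_i$ to $k_0(\bar x_i)\rho_ik_i(\infty)^{-1}$.

At $\lambda=0$ and $x=\bar x$, the system decouples and its solutions do not depend on $\rho$. The boundary conditions become $\mathcal B=0$, where
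$$\mathcal B=\Pi_-Q-S(0,\bar x_i,\Pi_+Q)\ \text{ on }\partial M_0,\qquad\mathcal B=\Pi_+Q\ \text{ on }\partial M_i.$$

Call the balls removed from $X$ and $S^4$ the *caps*. By (G1) and uniqueness of small solutions, the boundary value of an instanton near $A_j$ on a cap satisfies $\mathcal B=0$. In particular $(a,o)=0$ solves (8).

Conversely, if $\mathcal B=0$, the solution $u$ or $v$ of Section 3 fills in the cap. These solutions decay quadratically. They therefore give connections with bounded coefficients on the cap, depending smoothly in $L^\infty$ on the boundary value.

### Step 3. The linearization

**Lemma 3.** *At $(a,o)=0$, $x=\bar x$, $\lambda=0$, the derivative of (8) in $(a,o)$ is surjective, and its kernel is isomorphic to $\mathcal H$.*

*Proof.* **Fredholm property.** First consider $d^*\oplus d^+$ on the round cylinder $[0,1]\times S^3$. Prescribe the normal component at both ends, $\Pi_-$ of the coclosed part on the left, and $\Pi_+$ on the right. This problem splits into $\partial_t-L$ on coclosed forms and a scalar Neumann problem. It is Fredholm by separation of variables.

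On a boundary collar, our operator and its boundary condition $D\mathcal B$ differ from this model by $O(\delta^2)$ in norm, modulo compact terms. Patching collar and interior parametrices shows that the linearization is Fredholm.

**Solutions on caps.** On a cap, $d^+_{A_j}$ has a right inverse, being a small perturbation of $d^+$ on a ball. So every smooth solution of $d^+_{A_j}a=0$ on the closed cap is tangent to a curve of instantons of class $C^{10}$. By Step 2, its boundary value satisfies $D\mathcal B(a)=0$. In particular infinitesimal gauge transformations solve the linearized equations, and we may ignore the slice condition when proving surjectivity.

**Surjectivity.** The range is closed, and $D\mathcal B$ is onto because it is close to a projection. It therefore suffices to attain the data $(f,D\mathcal B(b))$ with $f$ and $b$ smooth.

For a form with no normal component near the boundary, the equation $d^+_{A_j}a'=f$ determines all normal derivatives from the tangential boundary value. By Borel's lemma there is a smooth $a'$ with boundary value $b$ such that $f-d^+_{A_j}a'$ vanishes to infinite order on $\partial M_j$.

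Extend this difference by zero over the caps. On the closed manifold, write it as $d^+_{A_j}a''+o$, with $o\in\mathcal O$ if $j=0$ and $o=0$ otherwise. Then $a''$ solves the homogeneous equation on the caps, so $D\mathcal B(a'')=0$. Thus $(a'+a'',o)$ attains the data. On each bubble, adding infinitesimal translations and dilations adjusts $Dn_i$ arbitrarily.

**Kernel.** Restriction, followed by projection to the slice, maps $\mathcal H^1_{A_j}$ to solutions of $d^+_{A_j}a=0$ and $D\mathcal B(a)=0$. This map is injective by Step 1.

Conversely, let $(a,o)$ lie in the kernel. Its boundary values are tangent to the manifolds $\{\mathcal B=0\}$. Differentiating the fillings of Step 2 extends $a$ to a bounded weak solution of $d^+_{A_j}a+o=0$ on the closed manifold. Pairing with $\mathcal H^2_{A_0}$ gives $o=0$. By Hodge theory, $a$ is then harmonic plus exact. Finally, $Dn_i=0$ selects a complement to $\mathbb R^5$ in $\mathcal H^1_{A_i}$. ∎

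Add to (8) the equation $\operatorname{pr}(a)=h$, where $\operatorname{pr}$ is an equivariant projection onto the kernel. The implicit function theorem applies uniformly over the compact set $G^N$. It gives a unique small solution $(a,o)$ for every point of a suitable $\mathcal P$. Define
$$\Xi=(A_j+a_j)_j,\qquad\chi=o.$$
These maps are equivariant and have the regularity of the system. The map $(\Xi,\rho,x,\lambda)$ is an embedding because $h=\operatorname{pr}(a)$.

In the interior, the curvature equations and slice conditions form an elliptic system. A parametrix expresses a cutoff of $a_j$ in $H^{m+1}$ as a smooth function of $a_j\in H^m_{\rm loc}$, $o$ and the parameters. In case (3) this function is analytic. Induction on $m$ gives the interior regularity.

This proves (2). With formula (4) for the necks, it also proves (3).

### Step 4. The gluing map is a chart

If $\chi=0$, join the pieces by the neck solutions, using $e^\xi$ and $\rho_i$ as transition functions. Use caps when $\lambda_i=0$. Tangential components agree across the boundary spheres, so the result is a bounded weak instanton. By (G2) it defines $\gamma\in\widehat{\mathcal M}$.

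The map $\gamma$ is $\Gamma$-invariant and does not depend on $\rho_i$ when $\lambda_i=0$. By (7), as $\mu\to0$ the neck solution converges to $u$ near the outer end and to $v$ near the inner end. It is also $O(r^2+y^2)$, so no energy is lost. With (G2), this proves that $\gamma$ is continuous.

**Injectivity.** We claim that $\gamma$ makes no further identifications once $\mathcal P$ is small. Otherwise there are two sequences of inequivalent parameters with equal images, both approaching $\{0\}\times G^N\times\{\bar x\}\times\{0\}$. We may assume that the set of vanishing scales is fixed.

Suppose $\lambda_i,\lambda_i'>0$. Choose a ball carrying more than half the mass of $e_i$. Its images under $f_{x_i,\lambda_i}$ and $f_{x_i',\lambda_i'}$ must meet, since each carries more than half the energy concentrating at $\bar x_i$. The ratio $\lambda_i/\lambda_i'$ stays bounded above and below, since $e_i$ has no atoms. So $f_{x_i,\lambda_i}^{-1}f_{x'_i,\lambda'_i}$ subconverges to a map $z\mapsto\nu z+z_0$ preserving $e_i$. This map is the identity.

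Now regard $n_i$ as a function of the centre and scale, measured in the coordinates $f_{x_i,\lambda_i}$. Along the sequence these functions converge in $C^1$ to a function with invertible derivative. Both choices are normalized, so eventually $(x_i,\lambda_i)=(x_i',\lambda_i')$. When $\lambda_i=0$, the same argument shows that the translation and dilation relating the two bubbles are trivial.

The two sets of pieces are therefore gauge equivalent. By the slice theorem, after acting by $\Gamma$ they coincide and the equivalence is the identity on them. In particular $h=h'$. On a neck with $\lambda_i>0$, the equivalence is constant in neck gauge, hence is the identity. So $\rho_i=\rho_i'$, a contradiction.

**Openness and continuity of the inverse.** Let a sequence in $\widehat{\mathcal M}$ converge to $\gamma(\zeta)$. If $\mathcal P$ is small, the normalization equations are nondegenerate at $\zeta$. We can therefore choose normalized centres and scales along the sequence. The slice theorem then gives gauges in which the pieces lie in the slices and converge to $\Xi(\zeta)$.

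The energy of $\mathfrak c$ on slightly enlarged caps is $O(\delta^4)$. By continuity of $\gamma$ and convergence of energy, late terms of the sequence have small energy on their enlarged necks or caps. By (G1), these are small solutions of (3), attached to the pieces by some $\rho\in G^N$.

So the pieces satisfy (8) with $o=0$. By uniqueness in the implicit function theorem, late terms lie in the image of $\gamma$. Their parameters subconverge, and injectivity shows that every limit is equivalent to $\zeta$. This proves (1). ∎

## 5. Proof of Theorem B

After a conformal change we may assume $\operatorname{Ric}(\bar x_1)=0$. The Bach tensor is conformally covariant. The hypothesis is also preserved, after enlarging $K_1$, because the change of rescaled normal coordinates is smooth in $(x,\lambda)$ up to $\lambda=0$.

Fix a small $\delta$. Let $K_0$ and $K_1$ contain neighbourhoods of the two boundary spheres of the first neck.

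### The logarithmic term

Apply $P_2$ to (3) and integrate:
$$\mu^{-2}P_2q|_{r=\mu}=P_2p-\int_\mu^1P_2R(r,q)\,\frac{dr}r.\tag{9}$$
From (7) and the estimates for $w_k$ and $W_k$,
$$q=u+v-\mu^2L^{-1}R_2p_2+O(\mu^2(r+y)).$$
Also $u=r^2u_2+O(r^3)$ and $v=y^2p_2+O(y^3)$. Taylor's formula gives
$$P_2R(r,q)=P_2\big(R(r,u)+R(0,v)+r\,\partial_rR(0,v)\big)+\mu^2T+O(\mu^2(r+y)),$$
where
$$T=T(x,p)=P_2\big(R_4p_2-R_2L^{-1}R_2p_2+D^2R(0,0)(u_2,p_2)\big).$$

Insert this in (9). The error term integrates to $O(\mu^2)$. Extending the first integral to $r=0$, and the next two to $y=0$, costs a further $O(\mu^2)$. Since $u_2=P_2p-\int_0^1P_2R(r,u)\,dr/r$, we obtain
$$\mu^{-2}P_2q|_{r=\mu}=u_2(x,p_+)+I_0(x,p_-)+\mu I_1(x,p_-)+T\mu^2\log\mu+O(\mu^2),\tag{10}$$
uniformly in $(x,p)$. Here
$$I_0=-\int_0^1P_2R(0,v)\frac{dy}y,\qquad I_1=-\int_0^1P_2\partial_rR(0,v)\frac{dy}{y^2}$$
are smooth and $G$-equivariant.

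**Lemma 4.** *If $\operatorname{Ric}(x)=0$, then $T=C\delta^4B(x)\cdot p_2$ for a universal constant $C\ne0$.*

*Proof.* Label representations of $SO(4)$ by pairs of spins. Then $p_2$ has type $(1,0)$, while $u_2$ and $T$ have type $(0,1)$. The Riemann tensor at $x$ is the Weyl tensor $\mathcal W$, of type $(2,0)\oplus(0,2)$.

The map $R(0,\cdot)$ is linear in $\mathcal W$, and all our constructions are $SO(4)$-equivariant. The product $\mathcal W\otimes(0,1)\otimes(1,0)$ contains no $(0,1)$, so the last term of $T$ vanishes. The product $\mathcal W\otimes\mathcal W$ contains no $(1,1)=\operatorname{Hom}(\Lambda^+,\Lambda^-)$. So the middle term vanishes, and we may discard all terms quadratic in curvature when computing $P_2R_4p_2$.

Omit the scaling factor $\delta^4$. Modulo quadratic terms, the quartic term of the metric in normal coordinates is
$$k=-\tfrac1{20}\nabla^2_{z,z}\mathrm{Rm}(\cdot,z,z,\cdot).$$
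Viewing $g_r$ as an endomorphism of $T^*S^3$, its star on two-forms is $(\det g_r)^{-1/2}g_r*$. Hence
$$P_2R_4p_2=-2P_2\big(k-\tfrac12\operatorname{tr}k\big)p_2.$$

For $I\in\Lambda^+$, $J\in\Lambda^-$, a unit vector $z$, and a symmetric $k$ with $kz=0$, we have
$$-2k(Iz,Jz)+\operatorname{tr}k\,\langle Iz,Jz\rangle=\langle k,IJ\rangle.$$
To check this, take $z=1\in\mathbb H$ and write $IJv=avb$ with $a,b$ imaginary quaternions. For imaginary $v$, one has $\langle v,avb\rangle=|v|^2\,a\cdot b-2(a\cdot v)(b\cdot v)$, which gives the identity.

Thus $P_2R_4$ acts on $p_2$ as a nonzero multiple of the trace-free part of the mean of $k$ over $S^3$. The mean of $z^kz^lz^mz^n$ is $\frac1{24}$ times the sum of the three pairings of Kronecker symbols. Modulo quadratic terms, the Bianchi identity gives
$$\nabla^k\nabla^l\mathrm{Rm}_{iklj}=\Delta\operatorname{Ric}_{ij}-\tfrac12\nabla_i\nabla_j\operatorname{Scal},\qquad\Delta=\nabla^k\nabla_k.$$
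So the mean of $k$ is
$$-\tfrac1{480}\big(3\Delta\operatorname{Ric}-\nabla^2\operatorname{Scal}\big).$$
Where $\operatorname{Ric}=0$, the Bach tensor is the trace-free part of $\frac12\Delta\operatorname{Ric}-\frac16\nabla^2\operatorname{Scal}$. The trace-free mean of $k$ is therefore $-B/80$. ∎

### The logarithm cannot be removed

Let $A^\lambda$ be as in Theorem B, and put $\mu=\lambda/\delta^2$. After fixed gauge changes, its limits near the boundary spheres are $A_0$ and $A_1$ in the trivializations of Step 1. Then $Q^{\rm out}(\mu)$ and $Q^{\rm in}(\mu)$ are $C^4$ up to $\mu=0$.

By (G1), the neck is a small solution of (3) with
$$q|_{r=1}=Q^{\rm out},\qquad q|_{r=\mu}=\mathrm{Ad}_{\rho(\mu)}Q^{\rm in}$$
for some $\rho(\mu)\in G$. We assume no regularity of $\rho(\mu)$. Put
$$Y_0=u_2(x,\Pi_+Q^{\rm out}),\qquad Y_1=\mu^{-2}P_2Q^{\rm in}-(I_0+\mu I_1)(x,\Pi_-Q^{\rm in}).$$
By (10), the $C^4$ function $P_2Q^{\rm in}$ is $O(\mu^2)$. Hence $Y_0$ and $Y_1$ are $C^2$ up to $\mu=0$. Equation (10) now reads
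$$\mathrm{Ad}_{\rho(\mu)}Y_1=Y_0+T\mu^2\log\mu+O(\mu^2).$$
Taking norms eliminates $\rho(\mu)$ from the left side:
$$|Y_1|^2-|Y_0|^2=2\langle Y_0,T\rangle\,\mu^2\log\mu+O(\mu^2).$$
The left side is $C^2$ and $o(\mu)$, so it is $O(\mu^2)$. Therefore $\langle Y_0,T\rangle\to0$.

Take a sequence $\mu\to0$ that defines a gluing angle and along which $\rho(\mu)$ converges. By Lemma 4, the limiting data satisfy
$$\langle u_2,\ B(\bar x_1)\cdot p_2\rangle=0.$$
In neck gauge $|c|\le C(r^2+y^2)$, so the gluing angle is the identity in this gauge. In the same gauge, $A_0$ has $b=r^2u_2+O(r^3)$ and $A_1$ has $b=y^2p_2+O(y^3)$. Hence $u_2$ and $p_2$ are nonzero constant multiples of $F_{A_0}(\bar x_1)$ and $\mathrm{Ad}_\rho F_{A_1}(\infty)$. This is (1). ∎
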